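# Descent for the cone conjecture: finite quotients, boundaries and fibrations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Morrison–Kawamata–Totaro cone conjecture descends to every finite quotient of a klt Calabi–Yau pair, answering a question of Gachet. In characteristic zero it also descends from the algebraic closure to the ground field. We deduce that the conjecture for all projective klt pairs follows from the case of terminal irreducible Calabi–Yau and symplectic varieties. Given good minimal models in the dimension of the fibre, the relative conjecture follows from the conjecture for the geometric generic fibre. In particular, the full conjecture holds unconditionally in relative dimension at most two.

## 1. Introduction

A *CY pair* $(X/S,\Delta)$ consists of a projective morphism $f:X\to S$ of normal quasi-projective complex varieties with $f_*\mathcal O_X=\mathcal O_S$, and a klt pair $(X,\Delta)$ with $K_X+\Delta\equiv_S0$. We omit $S$ when it is a point. We also consider projective, geometrically integral CY pairs over any field of characteristic zero.

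Boundaries have rational coefficients. This loses nothing: a real boundary can be perturbed to a rational one, inside the smallest rational affine space containing it, without changing the groups below.

In $N^1(X/S)$, let $\mathrm{Eff}$ be the cone generated by effective Cartier divisors, and put $\mathrm{Nef}^e=\mathrm{Nef}\cap\mathrm{Eff}$ and $\mathrm{Mov}^e=\overline{\mathrm{Mov}}\cap\mathrm{Eff}$. For a cone $C$, let $C^+$ be the convex hull of the rational points of $\overline C$.

A *fundamental domain* for a group $\Gamma$ acting on a cone $\mathcal K$ is a convex rational polyhedral cone $\Pi$ such that $\Gamma\Pi=\mathcal K$, and $\gamma\Pi^\circ\cap\Pi^\circ=\emptyset$ unless $\gamma$ acts trivially. The cone conjecture [Ka, To] asserts:

- **(N)** $\mathrm{Aut}(X/S,\Delta)$ has a fundamental domain on $\mathrm{Nef}^e(X/S)$.
- **(M)** The pseudo-automorphism group $\mathrm{PsAut}(X/S,\Delta)$ has a fundamental domain on $\mathrm{Mov}^e(X/S)$.

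Write (N⁺) and (M⁺) for the variants with $\mathrm{Nef}^+$ and $\mathrm{Mov}^+$, and (E) for the variant of (M) with $\mathrm{Eff}$. If $X$ is not $\mathbb Q$-factorial, then (M), (M⁺) and (E) refer to any small $\mathbb Q$-factorialization. "SQM" means small $\mathbb Q$-factorial modification.

### Previous results

*Quotients and ground fields.* The most general descent theorem I know is Gachet's [Ga]. It treats movable cones that are "well-clipped" in a self-dual homogeneous cone. It covers abelian varieties and most primitive symplectic varieties, and extends work of Oguiso–Sakurai, Monti–Quedo, Bright–Logan–van Luijk, Takamatsu and others. The movable cone of a Calabi–Yau threefold need not be well-clipped, and the general case is [Ga, Question 1.3]. Even the nef case for free actions on smooth varieties is recorded as open in [Ga, §1.3].

*Boundaries.* Totaro [To] proved the conjecture for surface pairs, and F. Xu [XuF] treated pairs with $\kappa(-K_X)\ge\dim X-2$. I know of no general reduction to the case $\Delta=0$.

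*Fibrations.* In relative dimension at most two, Moraga–Stark [MS] proved that there are finitely many orbits of chambers and faces, extending work of Kawamata [Ka] and Filipazzi–Hacon–Svaldi. Their theorem does not provide fundamental domains.

Building on [LZ], Li [Li] treated terminal fibrations, assuming good minimal models and the conjecture for the generic fibre over the *non-closed* field $\mathbb C(S)$. He obtained finiteness of minimal models and a *weak* fundamental domain on $\mathrm{Mov}^+$, which is allowed to have a nontrivial stabilizer. Choi–Li–Li–Zhou [CLLZ] start from the geometric generic fibre, but must shrink the base and pass to a cover of it.

### New results

**Theorem A.** *Let $(*)$ be any of* (N), (M), (N⁺), (M⁺), (E).

1. *Let $(Y,\Delta_Y)$ be a complex projective CY pair and $G\subset\mathrm{Aut}(Y,\Delta_Y)$ a finite group. Let $p:Y\to X=Y/G$, and define $\Delta$ by $K_Y+\Delta_Y=p^*(K_X+\Delta)$. If $(Y,\Delta_Y)$ satisfies $(*)$, so does $(X,\Delta)$.*
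2. *Let $(X,\Delta)$ be a projective CY pair over a field $k$ of characteristic zero. If $(X_{\bar k},\Delta_{\bar k})$ satisfies $(*)$, so does $(X,\Delta)$.*

**Theorem B.** *Let $(*)$ be any of* (N), (M), (N⁺), (M⁺). *Suppose that $(*)$ holds, in all dimensions, for projective $\mathbb Q$-factorial terminal varieties that are irreducible Calabi–Yau or irreducible symplectic in the sense of [HP]. Then $(*)$ holds for all complex projective CY pairs.*

Theorems A and B use no conjecture of the minimal model program. Let $\mathrm{GMM}_d$ be the statement that projective klt pairs of dimension $d$, with real boundary and effective log canonical class, have good minimal models. It is known for $d\le3$. Minimal models and log abundance have been announced in all dimensions [OAI], but I keep the hypothesis explicit.

**Theorem C.** *Let $(X/S,\Delta)$ be a $\mathbb Q$-factorial CY pair of relative dimension $d$. Assume $\mathrm{GMM}_d$, and that the geometric generic fibre satisfies* (M). *Then $(X/S,\Delta)$ satisfies* (M) *and* (N), *and has finitely many SQMs over $S$ up to $\mathrm{PsAut}(X/S,\Delta)$.*

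With [To, Theorem 4.1] this gives an unconditional statement.

**Corollary D.** *Both* (N) *and* (M) *hold for every $\mathbb Q$-factorial CY pair of relative dimension at most two.*

**Corollary E.** *Assume $\mathrm{GMM}_d$ for all $d$, and* (M) *for the irreducible varieties of Theorem B. Then* (N) *and* (M) *hold for every $\mathbb Q$-factorial CY pair $(X/S,\Delta)$. Moreover, every smooth complex projective variety of nonnegative Kodaira dimension has finitely many minimal models up to isomorphism.*

Corollary E follows from Theorems B and C, since the minimal models of a variety are SQMs of one another over the canonical model. The conjecture for irreducible Calabi–Yau varieties themselves is not proved here.

For a concrete application, take the Schoen threefolds for which (N) and (M) are proved in [GLSW, Theorem 1.6]. Both statements now hold unconditionally for all their finite quotients, and for all $\mathbb Q$-factorial CY pairs having such a quotient as geometric generic fibre.

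### Method

Cattaneo and Fu [CF] proved that a hyperkähler manifold has finitely many real structures. They move a fixed point of a finite group into a polyhedral fundamental domain, apply Looijenga's Siegel property, and pass from the action on $N^1$ to actual automorphisms by group cohomology. We use the same steps to control the *centralizer* of a finite group, which is what descent requires. An analogous argument for centralizers in CAT(0) groups is due to Ruane [Ru].

Theorem B also needs a construction that removes the boundary. Theorem C needs a substitute for Looijenga's theory, because relative movable cones can contain lines. The use of translations of the generic fibre in its proof comes from [Ka] and [Li].

## 2. Convex geometry

Let $V$ be a finite-dimensional real vector space with a lattice, preserved by all groups considered. For pseudo-automorphisms we use the lattice of Weil divisor classes.

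Let $C\subset V$ be a nonempty open convex cone whose closure contains no line, and let $\Gamma$ preserve $C$. Write $\Gamma^*$ for the image of $\Gamma$ in $\mathrm{GL}(V)$. Each $x\in C$ has finite stabilizer in $\Gamma^*$, since the stabilizer preserves the bounded open set $C\cap(x-C)$.

Say that $(C^+,\Gamma)$ has *polyhedral type* if $\Gamma\Pi\supset C$ for some rational polyhedral cone $\Pi\subset C^+$. A finite union of such cones works equally well, since we can take its convex hull. So the property passes to subgroups of finite index. We use three known facts.

- **(L1)** If $(C^+,\Gamma)$ has polyhedral type, then $\Gamma\Pi=C^+$, there is a fundamental domain on $C^+$, and $\Gamma^*$ is finitely generated [Lo, 4.1, 4.14, 4.15].
- **(L2)** For any $\Gamma$ and any rational polyhedral $\Pi\subset C^+$, the collection $\{\gamma\Pi\cap\Pi\}_{\gamma\in\Gamma}$ is finite [Lo, Theorem 3.8].
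- **(L3)** If $(C^+,\Gamma)$ has polyhedral type and $\Phi$ is a face of $C^+$, then $(\Phi,\mathrm{Stab}_\Gamma\Phi)$ has polyhedral type in the span of $\Phi$ [GLSW, Proposition 3.6].

For a projective pair, let $\mathcal K$ be the cone appearing in $(*)$ and $C$ its interior. By (L1), $(*)$ says exactly that $\mathcal K=C^+$ and that the action has polyhedral type.

**Lemma 2.1.** *Let a group $H$ act on $V$ with finite kernel, preserving $C$. Let $\Gamma,G\subset H$ be subgroups, with $G$ finite and $(C^+,\Gamma)$ of polyhedral type. Let $Z$ be the centralizer of $G$ in $\Gamma$. Then $(C\cap V^G)^+=C^+\cap V^G$, the action of $Z$ on this cone has polyhedral type, and $Z$ is finitely generated.*

*Proof.* Averaging over $G$ is a rational projection $V\to V^G$ that preserves $C$ and $\overline C$. This gives the equality of cones.

Choose $\Pi$ with $\Gamma\Pi=C^+$. We claim that
$$T=\{t\in H: t\Pi\cap\Pi\cap C\ne\emptyset\}$$
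is finite. An element $t\in T$ maps $t^{-1}\Pi\cap\Pi$ onto $t\Pi\cap\Pi$. So it maps the sum of the primitive ray generators of the first cone to the corresponding sum for the second. These sums lie in $C$, and by (L2) there are finitely many of them. Since stabilizers of points of $C$ are finite, the claim follows.

Let $x\in C\cap V^G$, and write $x=\gamma y$ with $\gamma\in\Gamma$ and $y\in\Pi$. For each $g\in G$, the element $\gamma^{-1}g\gamma$ fixes $y$, so it lies in $T$. Hence only finitely many maps $g\mapsto\gamma^{-1}g\gamma$ occur as $x$ varies. Let $\gamma_1,\dots,\gamma_r\in\Gamma$ realize them all. Then $\gamma\gamma_i^{-1}\in Z$ for some $i$, and
$$x\in Z\cdot(\gamma_i\Pi\cap V^G).$$
This proves polyhedral type.

The kernel of the action of $Z$ on $V^G$ fixes a point of $C$, so it is finite. Thus $Z$ is finitely generated by (L1). ∎

The next lemma is a Dirichlet construction that allows the cone to contain lines. A *cocycle* for a group $U\subset\mathrm{GL}(V)$ is a family of integral linear forms $(c_u)_{u\in U}$ satisfying
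$$c_{uv}(y)=c_v(y)+c_u(vy).$$

**Lemma 2.2.** *Let $M=UQ$ be a convex cone, with $Q$ rational polyhedral. Let $c$ be a cocycle such that $u\mapsto c_u(y)$ is bounded below for each $y\in M$, and such that $U_0=\{u:c_u=0\}$ is finite. Then $U$ has a fundamental domain on $M$.*

*Proof.* Let $q_1,\dots,q_n$ be integral generators of $Q$. The vectors $(c_u(q_j))_j\in\mathbb Z^n$ are bounded below in each coordinate. By Dickson's lemma there are $u_1,\dots,u_r$ such that each $c_u$ is at least some $c_{u_i}$ on all of $Q$. So $Q$ is the union of the rational polyhedral cones
$$Q_i=\{y\in Q:c_{u_i}(y)\le c_{u_j}(y)\text{ for all }j\},$$
and $c_{u_i}=\min_uc_u$ on $Q_i$. By the cocycle identity, $u_iQ_i$ lies in the convex cone
$$D=\{y\in M:c_u(y)\ge0\text{ for all }u\}.$$

The set $U_0$ is a subgroup preserving $D$. The cone $\Pi_0$ generated by all $U_0u_iQ_i$ is therefore rational polyhedral, $U_0$-invariant and contained in $D$. It satisfies $U\Pi_0=M$.

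If $y$ and $uy$ both lie in $D$, then $c_u(y)\ge0$ and $-c_u(y)=c_{u^{-1}}(uy)\ge0$. So $u\Pi_0^\circ\cap\Pi_0^\circ\neq\emptyset$ forces $c_u$ to vanish on an open set, that is, $u\in U_0$.

Finally, choose a rational linear form $\lambda$ with trivial stabilizer in $U_0$. Then $\{y\in\Pi_0:\lambda(uy)\ge\lambda(y)\text{ for all }u\in U_0\}$ is a fundamental domain. ∎

## 3. Proof of Theorem A

We use the following facts about a projective CY pair $(Y,\Delta_Y)$. A pseudo-automorphism taking an ample class to an ample class is an automorphism. The automorphisms of the pair fixing an ample numerical class form a group scheme of finite type. Its identity component $\mathrm{Aut}^0(Y,\Delta_Y)$ is an abelian variety of dimension $h^1(\mathcal O_Y)$ [Am, XuJ].

**Step 1: a common setting.** For (M), (M⁺) and (E) we may replace $X$ by a small $\mathbb Q$-factorialization. In part (1) we then replace $Y$ by the normalization of the new $X$ in $\mathbb C(Y)$.

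In part (1), put $k=k'=\mathbb C$. In part (2), put $Y=X_{k'}$ and $G=\mathrm{Gal}(k'/k)$, for a finite Galois extension $k'/k$ chosen below. In both cases $X=Y/G$.

For (N) and (N⁺), let $Y'=Y$ and $\Gamma=\mathrm{Aut}_{k'}(Y,\Delta_Y)$. Otherwise let $Y'$ be a small $\mathbb Q$-factorialization of $Y$ and $\Gamma=\mathrm{PsAut}_{k'}(Y',\Delta_{Y'})$. The group $G$ acts on $V=N^1(Y')$, and on $\Gamma$ by conjugation.

Pullback from $X$ and pushforward to $X$ preserve $\mathbb Q$-Cartier divisors, effectivity and movability. When $Y'=Y$ they also preserve nefness. Their composites are multiplication by $|G|$ and the operator $\sum_{g\in G}g$. Hence pullback identifies
$$N^1(X)=V^G,\qquad \mathcal K(X)=\mathcal K(Y')\cap V^G, \tag{1}$$
where $\mathcal K$ is the cone appearing in $(*)$.

In part (2), first choose $Y'$ over $\bar k$. Take $k'$ large enough to define $Y'$, a basis of $N^1(Y'_{\bar k})$, and finitely many (pseudo-)automorphisms generating the image of the geometric group in $\mathrm{GL}(N^1)$. This is possible by (L1). The argument for (1), applied to further finite Galois extensions, shows that the cones over $k'$ and $\bar k$ agree. So in both parts $(\mathcal K(Y'),\Gamma)$ has polyhedral type.

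**Step 2: the centralizer.** Let $A=\mathrm{Aut}^0(Y',\Delta_{Y'})$. Conjugating its action by an element of $\Gamma\rtimes G$ gives a connected algebraic family of pseudo-automorphisms fixing an ample class. These are automorphisms. Thus $\Gamma\rtimes G$ acts on $A$ by algebraic group automorphisms, semilinearly for $G$ in part (2).

Put $\overline\Gamma=\Gamma/A(k')$. Then $\overline\Gamma\rtimes G$ acts on $V$ with finite kernel. By Lemma 2.1 and (1), the group $\overline\Gamma^G$ is finitely generated and acts on $\mathcal K(X)$ with polyhedral type.

**Step 3: lifting.** For $\gamma\in\overline\Gamma^G$ with a lift $\tilde\gamma\in\Gamma$, let
$$\delta(\gamma)=[\,g\mapsto\tilde\gamma^{-1}g(\tilde\gamma)\,]\in H^1(G,A(k')).$$
This class vanishes exactly when $\gamma$ lifts to $\Gamma^G$. It satisfies $\delta(\gamma\gamma')=\gamma'^{-1}\cdot\delta(\gamma)+\delta(\gamma')$. The group $H^1(G,A(k'))$ may be infinite, but it is killed by $m=|G|$.

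Let $R$ be the ring of $k'$-endomorphisms of $A$ commuting with $G$. It is a finitely generated $\mathbb Z$-module. So the kernel $\Gamma_1$ of the conjugation map $\overline\Gamma^G\to(R/mR)^\times$ has finite index, and it acts trivially on $H^1(G,A(k'))$.

Therefore $\delta|_{\Gamma_1}$ is a homomorphism from a finitely generated group to an abelian group killed by $m$. Its image is finite. It follows that the image of $\Gamma^G$ has finite index in $\overline\Gamma^G$, so $(\mathcal K(X),\Gamma^G)$ has polyhedral type.

Elements of $\Gamma^G$ descend to automorphisms, respectively pseudo-automorphisms, of $X$ over $k$. They preserve $\Delta$, because they preserve $\Delta_Y$ and the ramification indices. Now (L1) proves $(*)$ for $(X,\Delta)$. ∎

## 4. Proof of Theorem B

In this section, pairs are complex projective and $(*)$ is one of (N), (M), (N⁺), (M⁺).

### Removing the boundary

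Let $(X,\Delta)$ be a $\mathbb Q$-factorial CY pair. Choose $m\ge4$ such that $B=m\Delta$ is Cartier, and let $s$ be a section cutting out $B$.

Let $\pi:W\to X$ be the $\mathbb P^{m-2}$-bundle with tautological class $\xi$ and homogeneous fibre coordinates
$$y_0\in H^0(\xi-\pi^*B),\qquad y_1,\dots,y_{m-2}\in H^0(\xi).$$
Define $y_{m-1}$ by
$$sy_0+y_1+\dots+y_{m-1}=0.$$
Put $H_i=\{y_i=0\}$ and $\Theta=(1-\frac1m)\sum_{i=0}^{m-1}H_i$.

**Proposition 4.1.** *The pair $(W,\Theta)$ is a $\mathbb Q$-factorial CY pair. If it satisfies $(*)$, so does $(X,\Delta)$.*

*Proof.* A projective bundle over $X$ is $\mathbb Q$-factorial. We have $K_W\sim\pi^*(K_X+B)-(m-1)\xi$ and $\sum H_i\sim m\xi-\pi^*B$. Hence $K_W+\Theta\sim_{\mathbb Q}\pi^*(K_X+\Delta)$.

*Singularities.* Outside $\Sigma=\{s=y_1=\dots=y_{m-2}=0\}$, the $H_i$ have simple normal crossings relative to the klt variety $X$. So the pair is klt there.

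Let $v$ be a divisorial valuation centred in $\Sigma$, and work in the chart $y_0=1$. Put $w_i=v(y_i)>0$ for $1\le i\le m-1$, and let $w_j$ be the least of these numbers. Then $v(s)\ge w_j$.

The $m-2$ functions $y_i$ with $i\neq0,j$ are affine fibre coordinates. So $(W,(1+\epsilon)\pi^*\Delta+\sum_{i\ne0,j}H_i)$ is log canonical for small $\epsilon>0$. The log discrepancy of $v$ on $W$ therefore satisfies
$$a_W(v)>\frac{w_j}m+\sum_{i\ne 0,j}w_i\ \ge\ \Big(1-\frac1m\Big)\sum_{i=1}^{m-1}w_i=v(\Theta).$$
Thus $(W,\Theta)$ is klt.

*Cones.* The degree $\ell$ on fibres is nonnegative on $\mathcal K(W)$, and $\ell^\perp=\pi^*N^1(X)$. We claim that the face $\mathcal K(W)\cap\ell^\perp$ equals $\pi^*\mathcal K(X)$.

Pullback preserves effectivity and movability, and it preserves and detects nefness. For the remaining implications, take $L$ very ample and consider $D\mapsto\pi_*(D\cdot L^{m-2})$. This rational linear map is a positive multiple of a left inverse of $\pi^*$. It preserves effectivity and movability, being restriction to a general complete intersection followed by a generically finite pushforward. The claim follows.

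*Groups.* By (L3), the stabilizer of this face acts on it with polyhedral type. So does its finite-index subgroup fixing every $H_i$. Let $\gamma$ lie in this subgroup.

Since $\gamma$ preserves $\ell^\perp$, it permutes the $\pi$-vertical prime divisors. It therefore preserves $\mathbb C(X)$, which consists of the functions with vertical divisor, and it induces a pseudo-automorphism of $X$. In the nef cases the induced map preserves the ample cone, so it is an automorphism.

It remains to see that $\Delta$ is preserved. For $i\ge1$, the function $u_i=y_i/y_1$ has $\gamma$-invariant divisor. So $\gamma^*u_i=c_iu_i$ with $c_i\in\mathbb C^*$ and $c_1=1$. The function $u=\sum_{i\geq1} u_i=-sy_0/y_1$ vanishes on $H_0$, hence so does $\gamma^*u=\sum c_iu_i$. Up to a scalar, the only linear relation among $y_1,\dots,y_{m-1}$ on $H_0$ is $\sum y_i=0$. Thus all $c_i=1$, and $\gamma$ preserves $\operatorname{div}u=\pi^*B+H_0-H_1$. So it preserves $B$. ∎

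### Birational descent

Versions of the next lemma appear in [GLSW] and [XuF]. We give a proof that needs no assumption on minimal models.

**Lemma 4.2.** *Let $g:(Z',\Delta')\to(Z,\Delta)$ be a crepant birational morphism of CY pairs, with $Z'$ $\mathbb Q$-factorial. If $(Z',\Delta')$ satisfies $(*)$, so does $(Z,\Delta)$.*

*Proof.* *Nef cases.* Since the singularities are rational, $g^*N^1(Z)$ is the space of classes trivial on all contracted curves. By the negativity lemma, a class on $Z$ is effective exactly when its pullback is. So $g^*\mathcal K(Z)$ is a face of $\mathcal K(Z')$. Its stabilizer preserves the set of contracted curves and descends to $Z$. Now apply (L3).

*Movable cases.* By [BCHM, Corollary 1.4.3], after small modifications of $Z$ and $Z'$ we may assume that $Z$ is $\mathbb Q$-factorial. Let $\mathcal E$ be the set of exceptional prime divisors. Its stabilizer $\Gamma_{\mathcal E}$ in $\Gamma=\mathrm{PsAut}(Z',\Delta')$ acts on $(Z,\Delta)$ by pseudo-automorphisms, compatibly with $g_*$. Also $g_*\mathcal K(Z')\subset\mathcal K(Z)$.

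We use Nakayama's negative part $N_\sigma$ [Na, Chapter III]. It is subadditive, and vanishes exactly on $\overline{\mathrm{Mov}}$. For $x\in\overline{\mathrm{Mov}}(Z)$, put
$$\tilde x=g^*x-N_\sigma(g^*x)\in\overline{\mathrm{Mov}}(Z').$$
Then $g_*\tilde x=x$, and $\tilde x$ is big or effective whenever $x$ is.

Any lift of $x$ to $\overline{\mathrm{Mov}}(Z')$ has the form $g^*x-E'$ with $E'$ effective and exceptional. Subadditivity gives $E'\ge N_\sigma(g^*x)$. Consequently
$$\tilde x+\epsilon E\notin\overline{\mathrm{Mov}}(Z')\qquad(E\in\mathcal E,\ \epsilon>0). \tag{2}$$

Let $\Pi$ be a fundamental domain on $\mathcal K(Z')$. In each face $\tau$ of $\Pi$ that contains a big class, fix a class $y_\tau=h_\tau+[D_\tau]$ with $h_\tau$ ample and $D_\tau$ effective.

Suppose that a prime divisor $E$ is not a component of $D_\tau$. For small $\epsilon$, the divisor $N_\sigma(y_\tau+\epsilon E)$ is bounded both by $\epsilon E$ and by $D_\tau$, so it vanishes. Hence, for $y$ in the relative interior of $\tau$, we have $y+\epsilon E\in\overline{\mathrm{Mov}}(Z')$ for small $\epsilon>0$.

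Now let $x$ lie in the interior of $\overline{\mathrm{Mov}}(Z)$. By [BCHM], the big class $\tilde x$ is semiample on an SQM, so it lies in $\mathcal K(Z')$. Choose $\gamma\in\Gamma$ with $\gamma\tilde x\in\Pi$. By (2), $\gamma(\mathcal E)$ consists of components of the finitely many $D_\tau$. So $\gamma$ lies in one of finitely many cosets $\gamma_j\Gamma_{\mathcal E}$, and
$$x\in\Gamma_{\mathcal E}\cdot g_*(\gamma_j^{-1}\Pi).$$

By (L1), this proves (M⁺) for $Z$ and shows that $g_*\mathcal K(Z')=\mathrm{Mov}^+(Z)$. In case (M), the lifts $\tilde x$ also give $g_*\mathcal K(Z')=\mathrm{Mov}^e(Z)$, which proves (M). ∎

### End of the proof

Let $(X,\Delta)$ be a CY pair. By Lemma 4.2 we may assume it is $\mathbb Q$-factorial, and by Proposition 4.1 it suffices to treat $(W,\Theta)$.

We have $K_W+\Theta\sim_{\mathbb Q}0$ [Am], and $\Theta$ has standard coefficients. The cyclic index-one cover therefore presents $(W,\Theta)$ as a quotient pair of a canonical variety with trivial canonical divisor. By Theorem A and Lemma 4.2, it suffices to treat a $\mathbb Q$-factorial terminalization $Z$ of that cover.

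By [HP, Theorem 1.5], $Z$ has a quasi-étale cover $\prod_{i\ge0}Y_i$, where $Y_0$ is abelian and the other factors are irreducible Calabi–Yau or irreducible symplectic. This cover corresponds to a finite-index subgroup $\prod G_i\subset\pi_1(Z_{\rm reg})$, with $G_i=\pi_1((Y_i)_{\rm reg})$.

Let $N$ be the normal core of this subgroup, and put $N'=\prod(N\cap G_i)$, which is normal in $N$. We obtain two *Galois* quasi-étale covers
$$\textstyle\prod Y_i'\longrightarrow Z_N\longrightarrow Z,$$
where each $Y_i'$ is a quasi-étale cover of $Y_i$. By Theorem A, applied twice, and Lemma 4.2, it suffices to treat $\prod Y_i''$, where $Y_i''$ is a small $\mathbb Q$-factorialization of $Y_i'$.

The abelian variety $Y_0''$ satisfies $(*)$ by [PS]. The other factors are terminal and remain irreducible Calabi–Yau or irreducible symplectic, so they satisfy $(*)$ by hypothesis.

These other factors have irregularity zero. So every Weil divisor on the product is linearly equivalent to a sum of pullbacks, and the product is $\mathbb Q$-factorial. By the Künneth formula, its cone $\mathcal K$ is the direct sum of the cones of the factors. The product of their groups acts on it with polyhedral type. ∎

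## 5. Proof of Theorem C

Put $K=\mathbb C(S)$, and let $(F,\Delta_F)$ be the generic fibre. Since $\overline K\cong\mathbb C$ as fields, [GLSW, Theorem 1.4] applies to the geometric generic fibre. It says that (M) and (E) are equivalent under $\mathrm{GMM}_d$. By Theorem A(2), **$(F,\Delta_F)$ satisfies (E) over $K$**.

Write
$$\Gamma=\mathrm{PsAut}(X/S,\Delta),\qquad V=N^1(X/S),\qquad N=N^1(F).$$
Let $V_0\subset V$ be the span of the vertical prime divisors. Then $V_0\subset\mathrm{Eff}(X/S)$, because each vertical divisor is contained in the pullback of an effective Cartier divisor on $S$.

With $\overline V=V/V_0$, there are $\Gamma$-equivariant surjections
$$\mathrm{Pic}(F)_{\mathbb R}\to\overline V\to N.$$
A class in $V$ is effective exactly when its image in $\overline V$ comes from an effective $\mathbb R$-divisor on $F$. Let $r:V\to N$ be restriction, and fix an integral $f$-ample class $h$.

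Under $\mathrm{GMM}_d$ we have the following form of Shokurov's geography of models ([LZ, Theorem 2.6]; see also [Li, §2.2]).

**(G)** *Every class in $\mathrm{Mov}^e(X/S)$ is nef on some SQM over $S$. Every rational polyhedral cone $Q\subset\mathrm{Eff}(X/S)$ is a finite union of relatively open rational polyhedral cones $Q_i^\circ$ such that, whenever $Q_i^\circ$ meets the nef cone of an SQM, it is contained in that cone.*

It follows that the convex cone $Q\cap\overline{\mathrm{Mov}}(X/S)$ is a union of closures of some of the $Q_i^\circ$, so it is rational polyhedral. It also follows that $Q$ meets only finitely many ample cones of SQMs.

### Extending pseudo-automorphisms

**Lemma 5.1.** *$\Gamma$ has finite index in $\mathrm{PsAut}(F,\Delta_F)$.*

*Proof.* By [Am] and [HX, Theorem 2.12], $K_X+\Delta\sim_{\mathbb Q,S}0$. Choose a rational $m$-canonical form $\omega$ with $\operatorname{div}\omega=-m\Delta+f^*L$, where $L$ is Cartier. A divisor $v$ over $X$ has log discrepancy
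$$a(v)=1+\tfrac1m\big(\operatorname{ord}_v\omega-v(f^*L)\big).$$

Let $\gamma\in\mathrm{PsAut}(F,\Delta_F)$. Then $\gamma^*\omega=\lambda\omega$, where $\lambda$ has no zeros or poles on $F$. So $\lambda\in K^*$. Since $\gamma$ acts trivially on $K$, we get
$$a(\gamma^nv)=a(v)+n\,v(\lambda)/m\qquad(n\in\mathbb Z).$$
All these numbers are positive, so $v(\lambda)=0$. Thus $\gamma$ preserves log discrepancies.

A klt pair has finitely many exceptional divisors with $a\le1$ [KM, Proposition 2.36]. Let $T\subsetneq S$ be a closed set containing the images of the vertical ones. The divisors over $X$ with $a\le1$ and image in $T$ form a finite set, which $\mathrm{PsAut}(F,\Delta_F)$ permutes. An element acting trivially on this set neither contracts nor extracts a divisor of $X$, and it preserves $\Delta$. So it lies in $\Gamma$. ∎

### Translations

Let
$$A=\mathrm{Aut}^0(F,\Delta_F),\qquad \mathcal A=A(K)\otimes\mathbb R,\qquad \Lambda=A(K)\cap\Gamma.$$
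By Lemma 5.1, $\Lambda$ spans $\mathcal A$.

For $y=[D]\in N$, the formula $\phi_y(a)=a_*D-D$ defines an element $\phi_y\in\mathrm{Hom}_K(A,\mathrm{Pic}^0F)_{\mathbb R}$, linear in $y$. For $y$ in $V$, $\overline V$ or $\mathrm{Pic}(F)_{\mathbb R}$, we define $\phi_y$ using the image of $y$ in $N$.

**Lemma 5.2.**

1. *$\phi_h$ is an isogeny. The endomorphisms $\rho_y=\phi_h^{-1}\phi_y$ are all symmetric for one Rosati involution, and $\rho_y$ has nonnegative eigenvalues when $y$ is effective.*
2. *There is a rational linear map $\psi:\mathrm{Pic}(F)_{\mathbb R}\to\mathcal A$ such that $\psi\phi_h=\mathrm{id}$, and $\psi(D)\in\rho_D\mathcal A$ for every effective $\mathbb R$-divisor $D$.*

*Proof.* Let $o:A_{\overline K}\to F_{\overline K}$ be the orbit map of a point. It is finite, since a faithful action of an abelian variety has finite stabilizers. So $o^*h$ is ample.

Equivariance gives $o^*\phi_y=\phi_{o^*y}$. Since $\dim A=\dim\mathrm{Pic}^0F$, the map $\phi_h$ is an isogeny. Moreover $\rho_y=\phi_{o^*h}^{-1}\phi_{o^*y}$, which is symmetric for the Rosati involution of $o^*h$.

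If $D$ is an effective Cartier divisor, then $o^*\mathcal O(D)$ has a nonzero section. This is clear for a general base point, and follows for every base point by semicontinuity. So for any effective $\mathbb R$-divisor $D$,
$$o^*D\sim_{\mathbb R}\textstyle\sum t_iD_i,\qquad t_i>0,\ D_i\ge0.$$
In particular $o^*D$ is nef, which completes the proof of (1).

Let $B$ be the identity component of $\bigcap\ker\phi_{D_i}$. Then $\sum t_iD_i$ is the pullback of an ample $\mathbb R$-divisor on $A_{\overline K}/B$. Hence the image of $\phi_{o^*D}$ on $A(\overline K)\otimes\mathbb R$ is the pullback of $\mathrm{Pic}^0(A_{\overline K}/B)\otimes\mathbb R$. This image contains $o^*D-[-1]^*o^*D$.

Therefore the map
$$D\mapsto\phi_{o^*h}^{-1}\big(\tfrac12(o^*D-[-1]^*o^*D)\big)\in A(\overline K)\otimes\mathbb R$$
has both properties in (2), over $\overline K$. Define $\psi$ by composing it with Galois averaging $A(\overline K)\otimes\mathbb R\to\mathcal A$, which commutes with every $\rho_y$. ∎

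By (E) for $F$ and Lemma 5.1, $\Gamma$ has a fundamental domain $\Pi$ on $\mathrm{Eff}(F)$.

**Lemma 5.3.** *There is a rational polyhedral cone $Q$ with $\Lambda Q=\mathrm{Eff}(X/S)\cap r^{-1}\Pi$. In particular, $\Gamma Q=\mathrm{Eff}(X/S)$.*

*Proof.* Let $D_1,\dots,D_k$ be effective $\mathbb Q$-divisors on $F$ whose classes generate $\Pi$. The map $\mathcal A\to\mathrm{Hom}(N,\overline V)$ given by $a\mapsto(y\mapsto\phi_y(a))$ has finite-dimensional image. Choose $a_1,\dots,a_n\in\Lambda$ spanning that image.

For $J\subset\{1,\dots,n\}$, put $a_J=\sum_{j\in J}a_j$. Let $Q\subset V$ be the preimage of the cone in $\overline V$ generated by all $(a_J)_*D_i$. Then $\Lambda Q\subset\mathrm{Eff}(X/S)\cap r^{-1}\Pi$.

Conversely, let $D'$ be effective on $F$, with class $y=\sum t_i[D_i]$ and $t_i\ge0$. Put $D=\sum t_iD_i$. Since $D'-D$ is numerically trivial, Lemma 5.2 gives
$$D'-D=\phi_h\big(\psi(D')-\psi(D)\big)\in\phi_y(\mathcal A).$$
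So in $\overline V$ we have $D'=D+\sum\lambda_j\phi_y(a_j)$ for some real $\lambda_j$.

After translating by an element of $\Lambda$, we may assume $0\le\lambda_j\le1$. Then $D'$ is a convex combination of the classes $D+\phi_y(a_J)=\sum_it_i(a_J)_*D_i$. ∎

### The nef cone and finiteness of SQMs

This step follows [LZ, GLSW, CLLZ]. The ample cone of each SQM has a $\Gamma$-translate meeting $Q$. So by (G) there are finitely many SQMs up to $\Gamma$.

For each $i$ such that some translate of $Q_i^\circ$ meets $\mathrm{Amp}(X/S)$, fix one such translate $\gamma_iQ_i^\circ$. By (G), its closure lies in $\mathrm{Nef}^e(X/S)$.

If an ample class $y$ lies in $\gamma Q_i^\circ$, then $\gamma_i\gamma^{-1}y$ is nef. So the open cone $\gamma_i\gamma^{-1}\mathrm{Amp}(X/S)$ meets $\mathrm{Amp}(X/S)$, and $\gamma_i\gamma^{-1}$ is an automorphism. Hence the $\mathrm{Aut}(X/S,\Delta)$-translates of the cones $\gamma_iQ_i^\circ$ cover the ample cone.

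The relative nef cone contains no line. So (L1) gives a fundamental domain on $\mathrm{Nef}^+(X/S)$ and shows that $\mathrm{Nef}^+\subset\mathrm{Nef}^e$. Conversely, an effective nef class lies in some $\gamma Q_i^\circ$, whose closure is nef by (G). Thus $\mathrm{Nef}^e=\mathrm{Nef}^+$, and (N) holds.

### The movable cone

Let $U$ be the kernel of $\Gamma^*\to\mathrm{GL}(N)$, where $\Gamma^*\subset\mathrm{GL}(V)$. Let $U'\subset U$ be the image of $\Lambda$. It has finite index, by the facts recalled at the start of §3. Put
$$M=\mathrm{Mov}^e(X/S)\cap r^{-1}\Pi=U\cdot\big(Q\cap\overline{\mathrm{Mov}}(X/S)\big).$$

A fundamental domain for $U$ on the convex cone $M$ is also one for $\Gamma$ on $\mathrm{Mov}^e(X/S)$. Indeed, $\Gamma M=\mathrm{Mov}^e(X/S)$. If the interior of the domain meets its $\gamma$-translate, then applying $r$ shows that $\gamma$ acts trivially on $N$.

It remains to construct a cocycle as in Lemma 2.2. We model it on a Néron–Tate height. Let
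$$\mathcal A_0=\{a\in\mathcal A:\phi_h(a)=0\text{ in }\overline V\},\qquad\mathcal B=\mathcal A/\mathcal A_0.$$
The subspace $\mathcal A_0$ is rational, and $\phi_h$ embeds $\mathcal B$ in $\overline V$.

**Lemma 5.4.** *If $a\in\Lambda$ maps into $\mathcal A_0$, then $a$ has finite order on $V$.*

*Proof.* Each vertical prime divisor has finite $\Gamma$-orbit, since its image in $S$ is fixed. After replacing $a$ by a power, we may assume that it acts trivially on $V_0$.

Put $e=ah-h\in V_0$. Then $a^nh=h+ne$ for all $n\in\mathbb Z$. The cone generated by $h,e,-e$ is rational polyhedral and effective, so it meets finitely many ample cones of SQMs. Hence some positive power $a^n$ preserves $\mathrm{Amp}(X/S)$.

Then $h+jne$ is ample for all $j\in\mathbb Z$, which forces $e=0$. So $a$ is an automorphism fixing an ample class, and it has finite order on $V$. ∎

The lemma has two consequences.

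First, the homomorphism $U'\to\mathcal B$, $u\mapsto\bar u$, determined by $\phi_h(\bar u)=uh-h$, has torsion kernel. A torsion group of lattice automorphisms is finite, so this kernel is finite. The image is discrete.

Second, $\phi_y(\mathcal A_0)=0$ in $\overline V$ for every $y$. Equivalently, $\rho_y\mathcal A_0\subset\mathcal A_0$. So $\mathcal B_{\mathbb Q}$ is a module over the $\mathbb Q$-algebra $R$ generated by the $\rho_y$ with $y$ rational.

The algebra $R$ is stable under the positive Rosati involution $\dagger$, so it is semisimple. Embed $\mathcal B_{\mathbb Q}$ in a free module $R^n$, and restrict the form $\sum_i\mathrm{Tr}(\alpha_i\beta_i^\dagger)$. This gives a rational positive definite inner product $\langle\ ,\ \rangle$ on $\mathcal B$ for which every $\rho_y$ is self-adjoint. By Lemma 5.2(1), $\rho_y$ is positive semidefinite when $y$ is effective.

The kernel of $\mathrm{Pic}(F)_{\mathbb R}\to\overline V$ is $\phi_h(\mathcal A_0)$. So $\psi$ induces a rational linear map $\bar\psi:V\to\mathcal B$, and
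$$\bar\psi(uy)=\bar\psi(y)+\rho_y\bar u\qquad(u\in U').$$
For $u\in U'$, define
$$c_u(y)=2\langle\bar u,\bar\psi(y)\rangle+\langle\bar u,\rho_y\bar u\rangle.$$
This is linear in $y$, and it is integral after rescaling the inner product. The cocycle identity follows from the self-adjointness of $\rho_y$.

If $y$ is effective, Lemma 5.2(2) gives $\bar\psi(y)=\rho_yb$ for some $b\in\mathcal B$. Hence
$$c_u(y)=\langle\bar u+b,\rho_y(\bar u+b)\rangle-\langle b,\rho_yb\rangle\ \ge\ -\langle b,\rho_yb\rangle .$$
If $r(y)=r(h)$, then $\rho_y=1$, so $c_u(y)\to\infty$ as $u$ leaves finite subsets of $U'$.

Finally we transfer $c$ to $U$. Let $t_1,\dots,t_k$ represent the cosets $U'\backslash U$. For $u\in U$ and each $i$, let $j(i)$ be the unique index with $t_{j(i)}ut_i^{-1}\in U'$, and put
$$\hat c_u(y)=\sum_ic_{t_{j(i)}ut_i^{-1}}(t_iy).$$
The factorization $t_luvt_i^{-1}=(t_lut_j^{-1})(t_jvt_i^{-1})$ shows that $\hat c$ is a cocycle for $U$. At each effective class it is bounded below, term by term.

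Each map $u\mapsto t_{j(i)}ut_i^{-1}$ is finite-to-one, and $r(t_ih)=r(h)$. So $\hat c_u(h)\to\infty$ as $u$ leaves finite subsets of $U$. In particular, $\{u:\hat c_u=0\}$ is finite.

Lemma 2.2 now gives a fundamental domain for $U$ on $M$. This proves (M) and completes the proof of Theorem C. ∎
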